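# Simultaneous embedded resolution of μ-constant families without Newton non-degeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leyton-Álvarez, Mourtada and Spivakovsky proved that Newton non-degenerate μ-constant deformations admit simultaneous embedded resolutions. We remove the non-degeneracy hypothesis for surfaces in $\mathbb C^3$, with any number of parameters and without base change. In every dimension we prove that each μ-constant deformation admits a simultaneous embedded dlt modification. The main tool is a maximum principle for fibre integrals of pluricanonical forms.

## 1. Results

Let $T=(\mathbb C^l,0)$ and $F\in\mathbb C\{x_1,\dots,x_{n+1},t_1,\dots,t_l\}$. Assume that $F(0,t)=0$ and that $F_0$ has an isolated critical point at $0$. The family is *μ-constant* if the Milnor number of $F_t$ at $0$ is independent of $t$. Put $\mathcal V=\{F=0\}$ and $\Sigma=\{0\}\times T$.

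We consider proper bimeromorphic morphisms $\pi:\mathcal Y\to(\mathbb C^{n+1}\times T,0)$, with $\mathcal Y$ normal, that are isomorphisms outside $\Sigma$. Let $\mathcal D$ be the reduced total transform of $\mathcal V$. Let $U\subset\mathcal Y$ be the open set where $\mathcal Y$ is smooth over $T$ and $\mathcal D$ has simple normal crossings (snc) relative to $T$.

We call $\pi$ a **simultaneous embedded resolution** if $U=\mathcal Y$. For $n=2$ this implies the definition in [LMS]. Indeed, $F\circ\pi$ is then locally a monomial in fibre coordinates. The fibres of the strict transform of $\mathcal V$ are smooth, and connected because $\mathcal V$ is normal, so they resolve the surfaces $V_t$.

We call $\pi$ a **simultaneous dlt modification** if:

1. $\pi$ is projective, $\mathcal Y\to T$ is flat, and $K_{\mathcal Y}+\mathcal D$ is $\mathbb Q$-Cartier and $\pi$-nef;
2. each fibre $Y_t$ is normal and bimeromorphic over $\mathbb C^{n+1}$, and $D_t=\mathcal D|_{Y_t}$ is reduced;
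3. each $(Y_t,D_t)$ is log canonical (lc), and all its lc centres meet $U$.

Thus each $(Y_t,D_t)$ is a divisorial log terminal (dlt) minimal model of an embedded resolution of $V_t$, and all its strata deform with $t$.

**Theorem A.** *Let $n=2$. The family $F$ is μ-constant if and only if it admits a simultaneous embedded resolution.*

**Theorem B.** *For every $n\ge1$, every μ-constant family admits a simultaneous dlt modification.*

**Corollary C.** *Every μ-constant family of surface singularities in $\mathbb C^3$ is topologically right-trivial.*

For an isolated singularity $f$, take an embedded resolution $W$ with reduced total transform $D$. Let $\mathfrak a_m(f)$ be the ideal of germs $g$ such that $g\,(dx/f)^{\otimes m}$ is a section of $m(K_W+D)$.

**Corollary D.** *For all $n,m\ge1$, the logarithmic plurigenus $\dim\mathbb C\{x\}/\mathfrak a_m(F_t)$ is constant in a μ-constant family.*

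### Previous results

The main theorem of [LMS], which extends work of Oka, gives the equivalence in Theorem A in every dimension, provided that all $F_t$ are Newton non-degenerate. Eyral and Oka [EO] construct simultaneous resolutions for certain weighted homogeneous families of surfaces. Laufer [La] constructs non-embedded simultaneous resolutions of Gorenstein surfaces, assuming that the topology of the link is constant. Ishii [Is], Okuma [Ok] and Kollár [Ko3, Ch. 5] construct simultaneous canonical or lc modifications, assuming that suitable plurigenera or volumes are constant.

From μ-constancy alone, one knows the constancy of the spectrum (Varchenko, Steenbrink), which covers $m=1$ in Corollary D. One also knows equimultiplicity [FP] and, for $n\neq2$, topological triviality [LR].

Corollary C is the case left open by Lê and Ramanujam. It was known for linear families [Pa] and non-degenerate families [Ab]. I recall a 2026 announcement of its one-parameter case by OpenAI, which I have not been able to consult, so I claim no priority for that corollary. Combined with [La], that statement would give a non-embedded simultaneous resolution.

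To my knowledge, Theorems A and B, and Corollary D in this generality, are new. I do not prove Theorem A for $n\geq3$. In those dimensions the fibres in Theorem B may still be singular.

### Tools from birational geometry

We use adjunction and inversion of adjunction [Ko1, 4.9], and the following facts.

**(M1)** The lc centres of a dlt pair $(X,\Theta)$ are the irreducible components of intersections of components of $\lfloor\Theta\rfloor$. They are normal, have the expected codimension, and carry an effective different [Ko1, 4.16–4.19].

**(M2)** Klt varieties are Cohen–Macaulay. Finite covers that are étale in codimension one preserve the properties klt and lc, and map lc centres onto lc centres [KM, 5.20 and its proof, 5.22].

**(M3)** Let $h:W\to X$ be a log resolution, with $K_W+\Delta=h^*(K_X+\Theta)$ and $\Theta\ge0$. Then $\Delta^{\ge1}$ has connected intersection with each fibre of $h$ [KM, 5.48].

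**(M4)** Let $(X,\Theta)$ be dlt and let $c:X\to X^c$ be projective with connected fibres, with $K_X+\Theta\sim_{\mathbb Q,c}0$. Among the lc centres meeting a given fibre, the minimal ones all have the same dimension [Ko2, Theorem 10].

## 2. A maximum principle

The area measure $dA$ on $\mathbb C$ is normalized so that the unit disc has area $1$.

Let $T$ be a smooth variety of dimension $l\geq1$, let $o\in T$, and let $T^\circ\subset T$ be dense and Zariski open. Let $B\subset\mathbb A^1_s\times T$ be a Zariski neighbourhood of $(0,o)$, and put $B^*=B\setminus\{s=0\}$. Let $p:X\to B^*$ be smooth and projective of relative dimension $n$, with $X$ irreducible. For $0\ne\sigma\in H^0(X,\omega_{X/B^*}^{\otimes m})$, define the continuous function
$$\Phi(b)=\int_{X_b}|\sigma|^{2/m}.$$

**Proposition 1.** *There are holomorphic coordinates $(\tau,t')\in\mathbb C\times\mathbb C^{l-1}$ centred at $o$, and constants $r,\eta,C>0$, with the following properties. The set $\{r\le|\tau|\le4r,\ |t'|\le\eta\}$ lies in $T^\circ$. For $0<|s|\le\eta$ and $|t'|\le\eta$, put*
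$$M(s,t')=\int_{2r\le|\tau|\le3r}\Phi(s,\tau,t')\,dA(\tau).$$
*Then, on the disc $|\tau|<r$:*

*(a) $\Phi(s,\tau,t')\le C\,M(s,t')$;*

*(b) $\Phi(s,\tau,t')+C\,M(s,t')|\tau|^2$ is subharmonic in $\tau$.*

The point is that $C$ does not depend on $s$. The cyclic cover and the comparison of Kodaira–Spencer maps below are ideas of Viehweg and Zuo [VZ].

*Proof.* **Step 1: the cover.** Let $X'$ be a projective resolution of an irreducible component of $\{u^m=\sigma\}$ in the total space of $\omega_{X/B^*}$. We obtain a generically finite map $\rho:X'\to X$ and a section $u$ of $\rho^*\omega_{X/B^*}$. Fix a Kähler form on the quasi-projective manifold $X'$ by restricting a Fubini–Study form.

Outside a proper closed subset of $B^*$, the family $X'\to B^*$ is smooth and $\rho$ has degree $\deg\rho$ on the fibres. Let $\Gamma$ be the closure of this subset in $B$. It has dimension at most $l$ and no component inside $\{s=0\}$, so it does not contain $\{s=0\}$.

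Choose coordinates so that the $\tau$-axis in $\{0\}\times T$ lies neither in $\Gamma$ nor in $T\setminus T^\circ$. Take $r$ small, and then $\eta$ small. Then the polydisc $\{|s|\le\eta,\ |\tau|\le 4r,\ |t'|\le\eta\}$ lies in $B$, and its part with $|\tau|\geq r$ misses $\Gamma$ and lies over $T^\circ$.

Fix $(s,t')$ with $s\ne0$, and let $\mathbb D$ be the disc $|\tau|\le4r$. It meets $\Gamma$ in finitely many points, all with $|\tau|<r$. Over $\mathbb D\setminus\Gamma$, the primitive parts of $H^n(X'_\tau)$ form a polarized variation of Hodge structure. Let $\bigoplus E^{n-j,j}$ be its graded bundle, with the Hodge metric. Let $\theta$ be its Higgs field evaluated on $\partial/\partial\tau$.

The section $u$ gives a holomorphic section $e_0$ of $E^{n,0}$, and $\|e_0\|^2$ is a fixed positive multiple of $\Phi$. Put
$$e_j=\theta^je_0,\qquad e=e_0+\dots+e_n .$$

**Step 2: $\|e\|$ is bounded on $\mathbb D\setminus\Gamma$.** For $\tau\notin\Gamma$, pullback of forms maps the first of the following exact sequences on $X'_\tau$ to the second:
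$$0\to\rho^*\Omega^{k-1}_{X_\tau}\xrightarrow{d\tau\wedge}\rho^*\big(\Omega^k_{X_{\mathbb D}}|_{X_\tau}\big)\to\rho^*\Omega^k_{X_\tau}\to0,$$
$$0\to\Omega^{k-1}_{X'_\tau}\xrightarrow{d\tau\wedge}\Omega^k_{X'_{\mathbb D}}|_{X'_\tau}\to\Omega^k_{X'_\tau}\to0 .$$
By Griffiths' description of the Higgs field, the connecting map of the second sequence is $\theta$.

Since $p$ is smooth over all of $\mathbb D$, including the points of $\Gamma$, the field $\partial/\partial\tau$ has a smooth lift $\xi$ of type $(1,0)$ on $X_{\mathbb D}$. Up to sign, the connecting map of the first sequence is contraction with the pullback of $\kappa=\bar\partial\xi|_{X_\tau}$.

Locally write $u=h\,\rho^*(dz_1\wedge\dots\wedge dz_n)$, where the $z_i$ are fibre coordinates on $X$ and $h$ is holomorphic on $X'$. Then the Dolbeault class $e_j$ is represented by
$$\pm h\,\rho^*\big(\kappa^j\lrcorner\,(dz_1\wedge\dots\wedge dz_n)\big).$$
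These local expressions are restrictions of smooth forms on $X'$, even near the singular fibres. As $X'_{\mathbb D}$ is compact, their pointwise norms are bounded independently of $\tau$. The volume of $X'_\tau$ is constant, so their $L^2$ norms are bounded too.

Up to a fixed constant, the Hodge norm of a primitive class is the $L^2$ norm of its harmonic representative. That representative minimizes the $L^2$ norm in its Dolbeault class. Hence $\|e\|$ is bounded. This bound may depend on $(s,t')$.

**Step 3: uniform estimates.** For a holomorphic section $v$ of the graded bundle, Griffiths' curvature formula [Sc, §7] gives
$$\partial_\tau\partial_{\bar\tau}\|v\|^2=\|\nabla_\tau v\|^2+\|\theta^*v\|^2-\|\theta v\|^2,\tag{1}$$
where $\nabla$ is the Chern connection. The $e_j$ are mutually orthogonal, so $\|\theta e\|\le\|e\|$. By (1) and Cauchy–Schwarz,
$$\partial_\tau\partial_{\bar\tau}\log\|e\|^2\ge-1$$
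wherever $e\neq0$. Thus $\exp(|\tau|^2)\|e\|^2$ is subharmonic off $\Gamma$. By Step 2 it extends subharmonically across $\Gamma$. Applying the Poisson inequality on the circles of radius between $2r$ and $3r$, we get
$$\sup_{|\tau|<r}\|e\|^2\le C_1\int_{2r\le|\tau|\le3r}\|e\|^2\,dA,$$
with $C_1$ depending only on $r$.

Each point of this annulus is the centre of a disc of radius $r$ that misses $\Gamma$. The Schwarz lemma for period maps [Sc, §3] gives $\|\theta\|\le c/r$ there. The constant $c$ depends only on the Hodge numbers, which are independent of $(s,t')$. So $\|e\|^2\le C_2\Phi$ on the annulus, and
$$\|e\|^2\le C_1C_2\,M(s,t')\qquad(|\tau|<r).$$
Off $\Gamma$, this gives (a). It also gives (b), because $\partial_\tau\partial_{\bar\tau}\|e_0\|^2\ge-\|e_1\|^2$ by (1). Both statements extend across the finite set $\Gamma\cap\mathbb D$, since $\Phi$ is continuous. ∎

## 3. An algebraic minimal model

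Let $F$ be μ-constant, with Milnor number $\mu$. Put $\mathfrak m=(x_1,\dots,x_{n+1})$ and $J=(\partial F/\partial x_i)_i$.

The ring $\mathbb C\{x,t\}/J$ is free of rank $\mu$ over $\mathbb C\{t\}$. By μ-constancy, each of its fibres is the local Milnor algebra of $F_t$ at $0$, which has length $\mu$. Therefore
$$\mathfrak m^\mu\subset J,\tag{2}$$
and the relative critical locus of $F$ is $\Sigma$.

**Reduction to an algebraic family.** Fix $d\ge\max(2\mu+2,\ \mu+n+2)$. By Tougeron's implicit function theorem [To, III.3.2], adding an element of $\mathfrak m^2J^2$ to $F$ amounts to a change of coordinates over $T$ that fixes $\Sigma$. By (2), we may therefore replace $F$ by its $(d-1)$-jet in $x$ plus a general form of degree $d$ in $x$. By Bertini's theorem, the projective closure of $\{F_0=0\}$ is then smooth outside the origin.

Polynomials of degree at most $d$ that vanish at $0$ and have Milnor number $\mu$ there form a locally closed algebraic set. The family $F$ maps $\operatorname{Spec}\mathbb C\{t\}$ to this set. By Popescu's theorem [Po], $\mathbb C\{t\}$ is a filtered colimit of smooth $\mathbb C$-algebras. So the map factors through a smooth affine variety.

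Both kinds of simultaneous modification are preserved by pullback along a holomorphic map between smooth bases. We may thus assume that **$T$ is a smooth affine variety of dimension $l\ge1$, and $F\in\mathcal O(T)[x]$ is μ-constant along all of $\Sigma=\{0\}\times T$.** Then (2) holds near every point of $\Sigma$.

**Compactification.** Let $F^h$ be the homogenization of $F$ of degree $d$, and put
$$\mathcal X=\{F^h(x_0,x,t)=s\,x_0^d\}\subset\mathbb P^{n+1}\times\mathbb A^1_s\times T .$$
Its affine part is $\mathbb A^{n+1}\times T$, with $s=F$. Near the fibre over $s=0$ and the base point of $T$, the non-smooth locus of $\mathcal X\to\mathbb A^1\times T$ is exactly $\Sigma$.

We can therefore shrink $T$, and restrict $\mathcal X$ to an affine open set $B\supset\{0\}\times T$, so that
$$\mathcal X\to B\ \text{ is projective, and smooth outside }\Sigma.$$
In particular, Proposition 1 applies to $X=\mathcal X|_{B^*}$. The variety $\mathcal X$ is smooth over $T$. We now write $\mathcal V=\{s=0\}\subset\mathcal X$, and we may assume $K_T\sim0$.

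**The model.** Take a projective log resolution $\mathcal W_0$ of $(\mathcal X,\mathcal V)$ that is an isomorphism outside $\Sigma$. Let $\mathcal D_0$ be the reduced divisor of $s$ on it. For small rational $\varepsilon>0$, the boundary $\mathcal D_0-\varepsilon\operatorname{div}s$ is klt and $\mathbb Q$-linearly equivalent to $\mathcal D_0$.

By [BCHM], a $(K_{\mathcal W_0}+\mathcal D_0)$-minimal model program with scaling over $\mathcal X$ therefore terminates. It produces a projective morphism $\pi:\mathcal Y\to\mathcal X$ that is an isomorphism outside $\Sigma$. The pair $(\mathcal Y,\mathcal D)$ is $\mathbb Q$-factorial and dlt, where $\mathcal D$ is the reduced divisor of $s$. The divisor
$$L=K_{\mathcal Y}+\mathcal D$$
is $\pi$-nef, hence $\pi$-semiample by the base point free theorem. The divisors $mL$ and $m(K_{\mathcal W_0}+\mathcal D_0)$ have the same direct image sheaf on $\mathcal X$.

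**Lemma 2.** *$L$ is semiample.*

*Proof.* Write $\pi_*\mathcal O(mL)=\mathfrak a_m\cdot\mathcal O(m(K_{\mathcal X}+\mathcal V))$. The ideal $\mathfrak a_m$ is trivial outside $\Sigma$. The form
$$\frac{\partial F}{\partial x_i}\,\frac{dx\wedge dt}{F}=\pm\frac{dF}{F}\wedge dx_1\wedge\dots\widehat{dx_i}\dots\wedge dx_{n+1}\wedge dt$$
has logarithmic poles on $\mathcal W_0$ over a neighbourhood of $\Sigma$. So $J\subset\mathfrak a_1$ there, and (2) gives $\mathfrak m^{m\mu}\subset\mathfrak a_m$.

Thus $\mathfrak a_m$ is generated by the monomials in $x$ of degree $m\mu$, together with some elements of $\mathcal O(T)[x]$ of smaller degree. The monomials have no common zero at infinity, so $\mathfrak a_m\otimes\mathcal O(m\mu)$ is globally generated. Since $K_{\mathcal X}+\mathcal V\sim\mathcal O(d-n-2)$ and $d-n-2\ge\mu$, the sheaf $\pi_*\mathcal O(mL)$ is globally generated. The lemma follows because $L$ is $\pi$-semiample. ∎

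We shall show that $\pi$ is a simultaneous dlt modification.

## 4. The fibres are log canonical

Fix any point $o\in T$ and any algebraic local coordinates $t_1,\dots,t_l$ at $o$. We shrink $T$ around $o$ when needed. Put $H=\operatorname{div}(t_1\cdots t_l)$ on $\mathcal Y$.

Given $\sigma\in H^0(\mathcal Y,mL)$, write $\sigma=\sigma_{\rm rel}\otimes(ds/s\wedge dt)^{\otimes m}$ over $B^*$. Let $\Phi$ and $\eta$ be as in Proposition 1 for $\sigma_{\rm rel}$. For $\varepsilon>0$, put
$$\Psi_\varepsilon(t)=\int_{|s|<\eta}\Phi(s,t)\,|s|^{2\varepsilon-2}\,dA(s).\tag{3}$$

**Proposition 3.** *The pair $(\mathcal Y,\mathcal D+H)$ is lc near $Y_o$. The morphism $\mathcal Y\to T$ is flat, $Y_o$ is normal and irreducible, $D_o$ is reduced, and $(Y_o,D_o)$ is lc.*

*Proof.* Let $T^\circ$ be a dense open set over which $(\mathcal W_0,\mathcal D_0)$ is relatively snc. In relative coordinates on $\mathcal W_0$ with $s=\prod z_i^{a_i}$, $a_i>0$, the integrand defining $\Psi_\varepsilon$ is $O(\prod|z_i|^{2\varepsilon a_i-2})$. So $\Psi_\varepsilon$ is locally bounded on $T^\circ$.

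Multiply Proposition 1(a) by $|s|^{2\varepsilon-2}$ and integrate over $s$. This shows that $\Psi_\varepsilon$ is bounded near $o$. Consequently
$$|\sigma|^{2/m}\,|s|^{2\varepsilon}\prod_j|t_j|^{2\varepsilon-2}$$
is integrable near the fibre over $(0,o)$.

By Lemma 2, the sections $\sigma$ generate $\mathcal O(mL)$ for suitable $m$. The integrability criterion for klt singularities now shows that
$$\big(\mathcal Y,\ \mathcal D-\varepsilon\operatorname{div}s+(1-\varepsilon)H\big)$$
is klt along that fibre, for all small rational $\varepsilon>0$. Letting $\varepsilon\to0$ proves the first assertion along $\mathcal D$. Outside $\mathcal D$ the pair is snc.

Since $\mathcal D$ is $\mathbb Q$-Cartier, no lc centre of $(\mathcal Y,H)$ lies in $\mathcal D$. So $(\mathcal Y,H)$ is dlt. By (M1), each component of $Y_o$ is a normal lc centre of dimension $n+1$, and is not contained in $\mathcal D$. Thus $Y_o$ is irreducible and generically reduced.

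As $\mathcal Y$ is Cohen–Macaulay, it follows that $\mathcal Y\to T$ is flat and $Y_o$ is reduced, hence normal. By adjunction $(Y_o,D_o)$ is lc. The divisor $D_o$ has integer coefficients, because $\mathcal Y$ is smooth at the smooth points of $Y_o$. So $D_o$ is reduced. ∎

The next lemma is a version of [K+, 18.22].

**Lemma 4.** *Let $(X,\Theta+\sum_{i=1}^k\operatorname{div}h_i)$ be lc, with $\Theta\ge0$. Suppose that the regular functions $h_i$ vanish at a scheme point $x$ of codimension at most $k$. Then they form a regular system of parameters at $x$, and $x\notin\operatorname{Supp}\Theta$.*

*Proof.* We use induction on $k$, the case $k=0$ being trivial. Let $E$ be a component of $\operatorname{div}h_k$ through $x$. Apply adjunction and the induction hypothesis to its normalization. At the points over $x$, the functions $h_1,\dots,h_{k-1}$ are regular parameters, and the different of $\Theta+\operatorname{div}h_k-E$ vanishes.

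By inversion of adjunction, $(X,\Theta+\operatorname{div}h_k)$ is plt at $x$. So near $x$ we have $\operatorname{div}h_k=E$, and $E$ is normal, hence regular. Therefore $X$ is regular at $x$, with parameters $h_1,\dots,h_k$. The different is now $\Theta|_E$, so $x\notin\operatorname{Supp}\Theta$. ∎

**Local covers.** Near a point of $\mathcal Y$, take the index-one covers of $K_{\mathcal Y}$ and of the components $\mathcal D_i$ of $\mathcal D$ through that point. Let $\widetilde{\mathcal Y}$ be a component of their normalized fibre product. It is a Galois cover with finite abelian group, étale over the smooth locus of $\mathcal Y$.

By (M2), $\widetilde{\mathcal Y}$ is klt, and so it is Gorenstein. The pullback of $\mathcal D_i$ is $\operatorname{div}z_i$ for a semi-invariant function $z_i$. The pullback of $(\mathcal Y,\mathcal D+H)$ is lc.

**Lemma 5.** *Let $\mathcal D_1,\dots,\mathcal D_k$ be distinct components of $\mathcal D$. Every irreducible component $Z$ of $\mathcal D_1\cap\dots\cap\mathcal D_k\cap Y_o$ has dimension $n+1-k$ and meets $U$.*

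*Proof.* Take the local cover near the generic point of $Z$, and let $\widetilde Z$ be a component over $Z$. It has codimension at most $k+l$. By Lemma 4, the map $(z_1,\dots,z_k,t)$ is smooth at a general point $\tilde y\in\widetilde Z$, and no other component of $\mathcal D$ contains $Z$.

Since $\tilde y$ is general, its stabilizer fixes $\widetilde Z$ pointwise. It also fixes $t$. So it acts trivially on the tangent space of the smooth germ $\{z_1=\dots=z_k=0\}$. Being finite, it acts trivially on this germ.

The germ dominates an lc centre of the dlt pair $(\mathcal Y,\mathcal D)$. Over a general point of that centre the cover is étale. Hence the stabilizer is trivial, and the image of $\tilde y$ lies in $U$. ∎

## 5. The fibres are dlt

**Proposition 6.** *Every lc centre of $(Y_o,D_o)$ meets $U$.*

*Proof.* **Step 1: restriction to a curve.** Take a log resolution of $(\mathcal Y,\mathcal D)$ that is an isomorphism over the snc locus. Its exceptional divisors have coefficient less than $1$ in the crepant boundary. Over a dense open subset of $T$, it is a relative log resolution, and $U$ is dense in every fibre of every stratum of the coefficient-one part.

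Choose the coordinates so that the curve $t_2=\dots=t_l=0$, with $o$ removed, lies in this open subset. Restrict everything to the curve, keep the notation, and write $t=t_1$. As in Proposition 3, the new $\mathcal Y$ is normal and $(\mathcal Y,\mathcal D+Y_o)$ is lc. The divisor $L$ remains semiample.

By the choice of the curve, every lc centre of $(\mathcal Y,\mathcal D+Y_o)$ not contained in $Y_o$ meets $U$. In particular $(\mathcal Y,\mathcal D)$ is dlt. Lemma 5 gives:

$(\ast)$ If $\bar S$ is an lc centre of $(\mathcal Y,\mathcal D)$, then every component of $\bar S\cap Y_o$ meets $U$.

**Step 2: strata.** Take a crepant dlt model $\mathcal Z$ of $(\mathcal Y,\mathcal D+Y_o)$ [Ko2, Proposition 5]. It is obtained by running a minimal model program over $\mathcal Y$ from a log resolution, so we may take it to be an isomorphism over $U$.

Let $\mathcal W\to\mathcal Z$ be a log resolution that is an isomorphism over the snc locus. Let $K_{\mathcal W}+\Delta$ be the pullback of $K_{\mathcal Y}+\mathcal D+Y_o$. A *stratum* will mean an irreducible component of an intersection of components of $\Delta^{=1}$. The strata are the birational transforms of the lc centres on $\mathcal Z$.

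For a component $E$ of $\Delta^{=1}$, put $a_E=\operatorname{ord}_Es$ and $b_E=\operatorname{ord}_Et$. There are three kinds of components:

- transforms of components of $\mathcal D$, with $a_E>0$ and $b_E=0$;
- the transform $E_0$ of $Y_o$, with $a_{E_0}=0$ and $b_{E_0}=1$;
- divisors exceptional over $\mathcal Y$, with $a_E,b_E>0$.

In the last case, the centre of $E$ misses $U$ and therefore lies in $\mathcal D\cap Y_o$. Call $E$ *vertical* if $b_E>0$. Call a stratum *horizontal* if it lies on no vertical component.

The lc centres of $(Y_o,D_o)$ are the images of the strata $Z_0\subsetneq E_0$. Fix such a $Z_0$. We must show that it meets $U$.

Let $c:\mathcal W\to\mathcal Y^c$ be the morphism over $B$, with connected fibres, defined by the semiample divisor $L$. Choose a closed point $q\in c(Z_0)$. Call a stratum *active* if it meets $c^{-1}(q)$. By (M4), all minimal active strata have the same codimension $N$. One of them lies in $Z_0$, so $N\ge2$.

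A multiple of $L$ comes from an ample line bundle on $\mathcal Y^c$. We can therefore choose $\sigma\in H^0(\mathcal Y,mL)$ that is nonzero over $q$ and vanishes on every inactive stratum.

**Step 3.** *No minimal active stratum is horizontal. If a minimal active stratum lies on exactly one vertical component, then that component is $E_0$ and the stratum meets $U$.*

Let $S$ be an active horizontal stratum, and let $w\in S\cap c^{-1}(q)$. The image $\bar S\subset\mathcal Y$ of $S$ is an lc centre that meets $U$. So $\bar S$ is normal and $S\to\bar S$ is birational. Let $y\in\bar S\cap Y_o$ be the image of $w$, and let $S_y\subset c^{-1}(q)$ be the fibre of $S$ over $y$.

By $(\ast)$, a component of $\bar S\cap Y_o$ through $y$ has a birational transform $Z'\subset S\cap E_0$. This is a stratum that meets both $U$ and $S_y$. In particular $Z'$ is active, so $S$ is not minimal.

Now let $Z$ be a minimal active stratum on exactly one vertical component. It is a divisor in a horizontal stratum $S$. Apply the preceding construction with $w\in Z$.

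Write $(K_{\mathcal W}+\Delta)|_S=K_S+\Delta_S$. Both $Z$ and $Z'$ are components of $\Delta_S^{=1}$ that meet $S_y$. By (M1) and (M3), the set $\Delta_S^{=1}\cap S_y$ is connected. By minimality, $Z$ meets no other component of $\Delta_S^{=1}$ inside $S_y$. Hence $Z=Z'$, which proves the claim.

In particular, every minimal active stratum lies over $t=0$. It also lies over $s=0$, because $N\ge2$.

**Step 4: asymptotics.** Let $r,\eta,C,M$ be given by Proposition 1 for $\sigma_{\rm rel}$. Put $\nu=|\sigma|^{2/m}|t|^{-2}$ and, for $\lambda>0$,
$$I(\varepsilon,\lambda)=\int_{|s|<\eta,\ |t|<r}|s|^{2\varepsilon}|t|^{2\lambda\varepsilon}\,\nu .$$
We claim that
$$R(\lambda):=\lim_{\varepsilon\to0}\lambda\,\varepsilon^NI(\varepsilon,\lambda)=\sum_Z m_Z\,\frac{\lambda}{\prod_{E\supset Z}(a_E+\lambda b_E)}.\tag{4}$$
Here $Z$ runs over the minimal active strata, and the numbers $m_Z\in(0,\infty)$ do not depend on $\lambda$. This is a standard residue computation (compare [BJ]), which goes as follows.

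In adapted local coordinates on $\mathcal W$,
$$\nu=|g|^{2/m}\prod|z_i|^{-2\beta_i}\,dV.$$
Here $g$ is a local equation of $\sigma$ as a section of the pullback of $mL$. The $\beta_i$ are the coefficients of $\Delta$, say $\beta_i=1$ for $i\le k$ and $\beta_i<1$ otherwise.

The function $g$ vanishes on all strata of codimension $N+1$. If $k>N$, it therefore lies in the ideal generated by the squarefree monomials of degree $k-N$ in $z_1,\dots,z_k$. In all cases:

$(\ast\ast)$ Locally, $\nu$ is dominated by a finite sum of measures $\prod|z_i|^{-2\gamma_i}dV$, with $\gamma_i\le\beta_i$ and at most $N$ of the $\gamma_i$ equal to $1$.

Next, $|s|^{2\varepsilon}|t|^{2\lambda\varepsilon}=(1+O(\varepsilon))\prod|z_i|^{2\varepsilon(a_i+\lambda b_i)}$, where $a_i,b_i$ are the orders of $s,t$ along $z_i=0$. For $a>0$, the measures $\varepsilon|z|^{2a\varepsilon-2}dA$ converge weakly to $a^{-1}\delta_0$.

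Away from the strata of codimension $N+1$, it follows that $\varepsilon^N|s|^{2\varepsilon}|t|^{2\lambda\varepsilon}\nu$ converges weakly. The limit is the sum, over the strata $Z$ of codimension $N$, of $\prod_{E\supset Z}(a_E+\lambda b_E)^{-1}$ times the residue measure of $\nu$ on $Z$.

By $(\ast\ast)$, each residue measure has finite mass $m_Z$, and small neighbourhoods of the strata of codimension $N+1$ carry uniformly small mass. Finally, $m_Z>0$ exactly when $\sigma|_Z\ne0$, that is, when $Z$ is active. These $Z$ lie over $(0,o)$, inside the domain of integration. This proves (4).

Over the annulus $2r\le|t|\le3r$, only horizontal strata occur. By Step 3, those of codimension $N$ are inactive. So $(\ast\ast)$ holds there with $N-1$ in place of $N$, and
$$C_\varepsilon:=C\int_{|s|<\eta}M(s)|s|^{2\varepsilon-2}dA(s)=O(\varepsilon^{1-N}).\tag{5}$$

**Step 5: $R$ is nondecreasing.** Let $\psi_\varepsilon(\varrho)$ be the mean of the function (3) on the circle $|t|=\varrho$. By Proposition 1(b), the function $\psi_\varepsilon(\varrho)+C_\varepsilon\varrho^2$ is nondecreasing on $(0,r)$.

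Use polar coordinates in $t$, and substitute $\varrho=rv^{1/(2\lambda\varepsilon)}$. Up to a fixed normalizing constant, this gives
$$\lambda\varepsilon^NI(\varepsilon,\lambda)=r^{2\lambda\varepsilon}\,\varepsilon^{N-1}\int_0^1\psi_\varepsilon\big(rv^{1/(2\lambda\varepsilon)}\big)\,dv .$$
We have $r^{2\lambda\varepsilon}\to1$ and $\int_0^1v^{1/(\lambda\varepsilon)}dv\to0$. By (5), replacing $\psi_\varepsilon(\varrho)$ by $\psi_\varepsilon(\varrho)+C_\varepsilon\varrho^2$ does not change the limit. Since $v^{1/(2\lambda\varepsilon)}$ increases with $\lambda$, the function $R$ is nondecreasing.

**Step 6: conclusion.** For a minimal active stratum $Z\subset E_0$, put
$$m'_Z=m_Z\prod_{E\supset Z,\ E\ne E_0}a_E^{-1}>0 .$$
By (4), $\lim_{\lambda\to0}R(\lambda)$ is the sum of all the $m'_Z$.

As $\lambda\to\infty$, the terms of (4) with at least two vertical components tend to $0$. By Step 3, every other term belongs to a stratum $Z\subset E_0$ that meets $U$, and it equals $m'_Z$.

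Step 5 therefore forces every minimal active stratum in $E_0$ to meet $U$. One of them lies in $Z_0$, so $Z_0$ meets $U$. ∎

Since $o\in T$ was arbitrary, Propositions 3 and 6 prove **Theorem B**.

## 6. Surfaces: proof of Theorem A

The implication from a simultaneous embedded resolution to μ-constancy is proved in [LMS, §1], without any non-degeneracy assumption.

For the converse, let $n=2$ and return to the model $\mathcal Y$ over the $l$-dimensional base $T$. We now work analytically near the compact set $D_o$. We first modify $\mathcal Y$ until the family of pairs is locally a product.

A *chart* at $y\in D_o$ is a presentation of the germ $(\mathcal Y,\mathcal D,y)$, over $T$, as a quotient
$$\big(\widetilde{\mathcal Y},\{z_1\cdots z_k=0\},\tilde y\big)/G.$$
Here $G$ is a finite abelian group acting over $T$, the $z_i$ are semi-invariant, and one of the following holds:

- **(i)** The map $(z_1,\dots,z_k,t)$ is smooth.
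- **(ii)** $k=1$, the map $(z,t)$ is flat, it is smooth where $z\ne0$, and its central fibre is a Du Val singularity.

**Lemma 7.** *Every $y\in D_o$ has a chart.*

*Proof.* Use the local cover of Section 4, with $G$ the stabilizer of a point $\tilde y$ over $y$. Its fibre $\widetilde Y_o$ is Gorenstein, and is étale over the smooth locus of $Y_o$. So it is normal. By (M2) and Proposition 6, the pair $(\widetilde Y_o,\sum\operatorname{div}z_i)$ is lc, and all its lc centres meet the preimage of $U$.

On that preimage, the divisors $\operatorname{div}z_i$ are smooth and transversal. Hence $(\widetilde Y_o,\operatorname{div}z_1)$ is plt, so $\{z_1=0\}$ is normal. By adjunction, this divisor, together with the remaining $z_i$, has the same properties.

After $k$ steps, we find that $S=\{z_1=\dots=z_k=0\}\subset\widetilde Y_o$ is normal, Gorenstein and klt, of dimension $3-k$. So either $S$ is smooth at $\tilde y$, or $k=1$ and $S$ is a Du Val singularity.

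The map $(z_1,\dots,z_k,t)$ is flat, because $\widetilde{\mathcal Y}$ is Cohen–Macaulay. If $S$ is smooth, we have (i). Otherwise, multiply $z=z_1$ by a unit so that $s=z^a$. It remains semi-invariant, since $z^a$ is invariant. Then $(z,t)$ is smooth where $z\ne0$, because $\mathcal Y$ is smooth over $B^*$. This gives (ii). ∎

**Lemma 8.** *Suppose that $y$ has a chart of type (ii), whose Du Val singularity has Milnor number $\mu_y$. After shrinking $T$, there is a proper modification of $\mathcal Y$ with the following properties. It is an isomorphism outside a section through $y$, and this section lies in the image of the critical locus of $(z,t)$. Every point over $y$ has a chart of type (i), or a chart of type (ii) with Milnor number less than $\mu_y$.*

Similar rescalings by root systems occur in work of de Borbon–Spotti and of Odaka on bubbling.

*Proof.* **A normal form.** Write the central fibre as $S=\mathbb C^2/\Gamma$, with $\Gamma\subset SL_2(\mathbb C)$ finite. The lifts to $(\mathbb C^2,0)$ of the automorphisms induced by $G$ form a finite group, which we linearize. Scalar multiplication then gives a $\mathbb C^*$-action on $S$ that commutes with $G$.

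So $S=\{g(x_1,x_2,x_3)=0\}$, where the $x_i$ are $G$-semi-invariant of weights $w_i>0$, and $g$ is weighted homogeneous of degree $\delta$. Let $\phi_1,\dots,\phi_{\mu_y}$ be a monomial basis of the Milnor algebra. Put $d_j=\delta-\deg\phi_j>0$.

The deformation $g+\sum c_j\phi_j$ is versal also for $G$-equivariant deformations (see [Ri] and [Sl, §2]; in the analytic setting, average the usual proof of versality over $G$). Therefore
$$\widetilde{\mathcal Y}=\Big\{g(x)+\sum_jc_j(z,t)\phi_j(x)=0\Big\}\subset\mathbb C^3_x\times\mathbb C_z\times T,$$
with $c(0,o)=0$ and with $G$ acting diagonally on $(x,z)$.

We use Brieskorn's description of this deformation [Br], [Sl]. Let $\mathfrak h$ be the Cartan algebra of the corresponding ADE type. The base of the deformation is the quotient of $\mathfrak h$ by the Weyl group, and the quotient map $P=(P_j)$ has $P_j$ homogeneous of degree $d_j/2$. The fibre over $P(v)$ has only Du Val singularities. Their Milnor numbers add up to the rank of the system of roots that vanish at $v$.

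**Rescaling.** For $z\neq0$, the point $c(z,t)$ lies outside the discriminant, and $P$ is a finite covering there. The complement of $\{z=0\}$ in a small polydisc has fundamental group $\mathbb Z$. So for some $e\ge1$ we can write
$$c(\zeta^e,t)=P(\gamma(\zeta,t)).$$
The map $\gamma$ is bounded, so it extends holomorphically across $\zeta=0$, with $\gamma(0,o)=0$.

For each root $\alpha$, the function $\alpha\circ\gamma$ vanishes at $(0,o)$ and has no zero outside $\{\zeta=0\}$. Hence it is a unit times $\zeta^{k_\alpha}$, with $k_\alpha\ge1$. After doubling $e$, we may write $\min k_\alpha=2b$.

The roots span $\mathfrak h^*$, so $\gamma=\zeta^{2b}\gamma'$ with $\gamma'$ holomorphic and $\gamma'(0,o)\ne0$. Thus
$$c_j(\zeta^e,t)=\zeta^{bd_j}P_j(\gamma'(\zeta,t)).\tag{6}$$

**The blow-up.** By (6), the section $\{x=z=0\}$ lies in $\widetilde{\mathcal Y}$, and $(z,t)$ is critical along it. Blow it up in the ambient space with weights $(bw_1,bw_2,bw_3,e)$. Take the strict transform of $\widetilde{\mathcal Y}$ and divide by $G$. Outside the section this glues with the identity of $\mathcal Y$. The result is covered by quotients of the following hypersurfaces by finite diagonal groups.

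In the $z$-chart we have $z=\zeta^e$ and $x_i=\zeta^{bw_i}x_i'$. The boundary is $\zeta=0$, and by (6) the equation is
$$g(x')+\sum_jP_j(\gamma'(\zeta,t))\,\phi_j(x')=0 .$$
The map $(\zeta,t)$ is flat, and is smooth for $\zeta\ne0$. Since $\gamma'(0,o)\ne0$, its central fibre has only Du Val singularities, of Milnor number less than $\mu_y$.

In the $x_1$-chart we have $x_1=\xi^{bw_1}$, $x_i=\xi^{bw_i}x_i'$ for $i=2,3$, and $z=\xi^ez'$. The boundary is $\xi z'=0$. By (6), $c_j$ is divisible by $z^{\lceil bd_j/e\rceil}$. So the equation has the form
$$g(1,x_2',x_3')+z'\cdot(\text{holomorphic})=0 .$$
Only the points with $\xi=z'=0$ remain to be considered. The curve $g(1,x'_2,x'_3)=0$ is smooth, by the Euler relation and because $g$ has an isolated singularity. So $(\xi,z',t)$ is smooth at these points, which gives charts of type (i). The $x_2$- and $x_3$-charts are treated in the same way. ∎

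*End of the proof of Theorem A.* A chart at $y$ induces charts of type (i) at all other nearby points of $D_o$. Since $D_o$ is compact, only finitely many points lack a chart of type (i). Apply Lemma 8 at these points, and repeat. The largest Milnor number drops at each round, so the process stops.

All the centres lie over $\Sigma$. In the first round, this is because the maps $(z,t)$ of Lemma 7 are smooth outside the preimage of $\Sigma$. In later rounds, the centres lie in the exceptional divisors $\zeta=0$ of the preceding round.

Now every point of $D_o$ has a chart of type (i). Complete $(z_1,\dots,z_k,t)$ to a coordinate system by semi-invariant functions. Then locally, over $T$,
$$(\mathcal Y,\mathcal D)\cong\big((\mathbb C^3,\{z_1\cdots z_k=0\})/G\big)\times T .$$

Apply functorial log resolution to the analytic pair $(\mathcal Y,\mathcal D)$ [BM], [Te]. It is an isomorphism where $\mathcal Y$ and $\mathcal D$ are smooth, and it commutes with smooth morphisms. Over each product neighbourhood, it is therefore the product of $T$ with a log resolution of the first factor.

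The result is smooth over $T$, its boundary is relatively snc, and it is an isomorphism outside $\Sigma$. Pulling it back to the original parameter space, as in Section 3, proves the theorem. ∎

## 7. Proofs of the corollaries

*Corollary C.* On a simultaneous embedded resolution, $F\circ\pi$ is a monomial in fibre coordinates near each point of $\pi^{-1}(0,0)$. So each real coordinate vector field on $T$ has local lifts that annihilate $F\circ\pi$. Patch these lifts by a partition of unity, and integrate them successively near the compact set $\pi^{-1}(0,0)$.

We obtain a smooth trivialization over $T$ that preserves $F\circ\pi$. It also preserves the fibrewise critical locus of $F\circ\pi$, which is $\pi^{-1}(\Sigma)$. Since $\pi$ is proper, the trivialization descends to a continuous family of homeomorphism germs $h_t$ of $(\mathbb C^3,0)$ with $F_t\circ h_t=F_0$. ∎

*Corollary D.* Use the algebraic model of Section 3. The sheaf $\mathcal O_{\mathcal Y}(mL)$ is Cohen–Macaulay [KM, 5.25]. So it is flat over $T$ and restricts to $\mathcal O_{Y_t}(m(K_{Y_t}+D_t))$. We have
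$$m(K_{Y_t}+D_t)\sim_{\mathbb Q}K_{Y_t}+(D_t-\varepsilon\operatorname{div}s)+(m-1)(K_{Y_t}+D_t).$$
By Kawamata–Viehweg vanishing, these restrictions have no higher direct images on $\mathcal X_t$. Hence $\pi_*\mathcal O(mL)$ is flat over $T$ and commutes with base change.

The pair $(Y_t,D_t)$ is lc, so its sections of $m(K_{Y_t}+D_t)$ agree with those on a log resolution. Thus $\mathfrak a_m\otimes\mathbb C(t)\to\mathcal O_{\mathcal X_t}$ is injective, with image $\mathfrak a_m(F_t)$. It follows that $\mathcal O_{\mathcal X}/\mathfrak a_m$ is flat over $T$. It is also finite over $T$, so its fibres have constant length. ∎

## References

- [Ab] O. M. Abderrahmane, *On deformation with constant Milnor number and Newton polyhedron*, arXiv:1503.02472.
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
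- [BJ] S. Boucksom, M. Jonsson, *Tropical and non-Archimedean limits of degenerating families of volume forms*, J. Éc. polytech. Math. 4 (2017).
- [BM] E. Bierstone, P. Milman, *Functoriality in resolution of singularities*, Publ. RIMS 44 (2008).
- [Br] E. Brieskorn, *Singular elements of semi-simple algebraic groups*, Actes ICM Nice, 1970.
- [EO] C. Eyral, M. Oka, *On Milnor–Orlik's theorem and admissible simultaneous good resolutions*, arXiv:2412.06384.
- [FP] J. Fernández de Bobadilla, T. Pełka, *Symplectic monodromy at radius zero and equimultiplicity of μ-constant families*, Ann. of Math. 200 (2024).
- [Is] S. Ishii, *Simultaneous canonical modifications of deformations of isolated singularities*, in Algebraic Geometry and Analytic Geometry, Springer, 1991.
- [K+] J. Kollár et al., *Flips and abundance for algebraic threefolds*, Astérisque 211 (1992).
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
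- [Ko1] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.
- [Ko2] J. Kollár, *Sources of log canonical centers*, arXiv:1107.2863.
- [Ko3] J. Kollár, *Families of Varieties of General Type*, Cambridge, 2023.
- [La] H. Laufer, *Weak simultaneous resolution for deformations of Gorenstein surface singularities*, Proc. Sympos. Pure Math. 40, Part 2 (1983).
- [LMS] M. Leyton-Álvarez, H. Mourtada, M. Spivakovsky, *Newton non-degenerate μ-constant deformations admit simultaneous embedded resolutions*, Compos. Math. 158 (2022); arXiv:2001.10316.
- [LR] Lê D. T., C. P. Ramanujam, *The invariance of Milnor's number implies the invariance of the topological type*, Amer. J. Math. 98 (1976).
- [Ok] T. Okuma, *Simultaneous good resolutions of deformations of Gorenstein surface singularities*, Internat. J. Math. 12 (2001).
- [Pa] A. Parusiński, *Topological triviality of μ-constant deformations of type f(x)+tg(x)*, Bull. London Math. Soc. 31 (1999).
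- [Po] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986).
- [Ri] D. S. Rim, *Equivariant G-structure on versal deformations*, Trans. Amer. Math. Soc. 257 (1980).
- [Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).
- [Sl] P. Slodowy, *Simple Singularities and Simple Algebraic Groups*, Lecture Notes in Math. 815, 1980.
- [Te] M. Temkin, *Functorial desingularization over Q: boundaries and the embedded case*, Israel J. Math. 224 (2018).
- [To] J.-C. Tougeron, *Idéaux de fonctions différentiables*, Springer, 1972.
- [VZ] E. Viehweg, K. Zuo, *On the isotriviality of families of projective manifolds over curves*, J. Algebraic Geom. 10 (2001).
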